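\documentclass[11pt]{article}
\usepackage{mathpazo}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title{On Low-Agreement Testing of Rows and Columns over Various Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the row-versus-column test: every row and every column of an $n\times n$ grid carries a polynomial of degree at most $d$, and a random row is compared with a random column where they cross. Polishchuk and Spielman proved that acceptance probability close to $1$ is explained by a bivariate polynomial. Chiesa, Manohar, and Shinkar extended this to any acceptance probability $\eps>0$ when $n$ is exponential in $d$, leaving open whether grids of polynomial size suffice. We show that they do. The required size depends on the characteristic.
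\begin{itemize}
\item \textbf{Arbitrary fields.} The test is sound at agreement $\eps$ on every grid with $n\ge Cd^2/\eps^3$, where $C$ is an absolute constant. An explicit family of examples shows that this is optimal in both $d$ and $\eps$.
\item \textbf{Prime fields and characteristic zero.} Here $n\ge Cd/\eps^6$ suffices, so the size is linear in the degree.
\end{itemize}
In both cases, $O(1/\eps)$ bivariate polynomials account for all accepting points outside an $\eps$ fraction of the grid.
\end{abstract}

\section{Introduction}

Recognizing a low-degree polynomial from its restrictions to lines is a basic task in coding theory and in the study of probabilistically checkable proofs (PCPs). The early tests for this task use lines parallel to the coordinate axes \cite{BFL91,AS98}. The case of two variables is especially important, as it underlies constructions of PCPs of nearly linear length \cite{PS94,BS08}.

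Formally, let $A$ and $B$ be subsets of size $n$ of a field $\F$. We are given a \emph{row} polynomial $r_b(X)$ for each $b\in B$ and a \emph{column} polynomial $c_a(Y)$ for each $a\in A$, all of degree at most $d$. The \emph{agreement} of this table is the fraction of pairs $(a,b)$ with $r_b(a)=c_a(b)$. Polishchuk and Spielman \cite{PS94} showed that if the agreement is close to $1$ and $n/d$ is at least a suitable constant, then most rows and columns are restrictions of one polynomial $Q(X,Y)$ of degree at most $d$ in each variable.

Much less is known when the agreement is small. One can obtain agreement $\eps$ by splitting the rows and columns into $1/\eps$ groups and using a different bivariate polynomial on each group. Chiesa, Manohar, and Shinkar \cite{CMS20} proved that every table with agreement $\eps$ contains structure of this kind, provided that $n$ is exponential in $d$. They left open whether this requirement can be reduced to a polynomial one. For tests that use lines or planes in all directions, fields of polynomial size have been known to suffice since the 1990s \cite{AS03,RS97}. This leads to the following question.

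\begin{center}\emph{How large must the grid be for a small agreement between rows and columns\\ to force a bivariate polynomial?}\end{center}

\subsection{Our Results}

We determine the answer for general fields up to a constant factor. Say that a polynomial $Q$ of degree at most $d$ in each variable \emph{explains} the pair $(a,b)$ if $Q(X,b)=r_b$ and $Q(a,Y)=c_a$.

\begin{theorem}[see Theorem~\ref{thm:general} for the formal statement]\label{thm:i1}
Over every field, if $n\ge Cd^2/\eps^3$, then $O(1/\eps)$ polynomials explain all but $\eps n^2$ of the agreeing pairs.
\end{theorem}

In particular, if the agreement is $\alpha>\eps$, then a single polynomial explains at least $(\alpha-\eps)^2n^2$ pairs (Remark~\ref{rem:single}). The evaluation sets $A$ and $B$ are arbitrary.

The theorem of Polishchuk and Spielman needs only $n=O(d)$, so one might expect the quadratic dependence on $d$ to be removable. In fact neither exponent in Theorem~\ref{thm:i1} can be improved.

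\begin{theorem}[see Theorem~\ref{thm:lower} for the formal statement]\label{thm:i2}
For every prime power $q$ and infinitely many $d$, there is a table with agreement $\alpha=\Theta(1/q)$ and $n=\Omega(d^2/\alpha^3)$ in which no polynomial explains more than $n$ pairs.
\end{theorem}

For $q=2$ the agreement tends to $1/2$ and $n$ is about $4d^2$. These examples rely on the Frobenius automorphism. Our last result shows that the quadratic barrier disappears when the characteristic is large.

\begin{theorem}[see Theorem~\ref{thm:prime} for the formal statement]\label{thm:i3}
Suppose that the characteristic of $\F$ is zero or at least $n$, as is the case for every prime field. Then the conclusion of Theorem~\ref{thm:i1} holds whenever $n\ge Cd/\eps^6$.
\end{theorem}

The dependence on $d$ is again optimal, because each row can be fitted to $d+1$ arbitrary columns. We do not know the optimal power of $\eps$ over prime fields.

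\subsection{Related Work}

\paragraph*{Axis-parallel tests.}
The proof in \cite{CMS20} applies the K\H{o}v\'ari--S\'os--Tur\'an theorem to find a complete bipartite subgraph, with more than $d$ vertices on each side, among the agreeing pairs. A dense graph need not contain such a subgraph unless $n$ is exponential in $d$, so a polynomial bound requires a different argument. Axis-parallel tests have also been studied for general tensor codes \cite{BS06}. With two factors, that generalization can fail even at high agreement \cite{Val05}.

\paragraph*{Sources of the techniques.}
Arora and Sudan \cite{AS03} analyzed the test with all lines by interpolating a surface and then factoring it. Harsha, Kumar, Saptharishi, and Sudan \cite{HKSS24} reached fields of linear size for that test. They interpolate using lines in two directions, and then extract a polynomial by Newton iteration using many lines through one point. Our proof of Theorem~\ref{thm:i1} follows this outline, but only two lines pass through each point. We therefore lift along an entire column and track degrees in the other variable, much as in the work of Ben-Sasson, Carmon, Ishai, Kopparty, and Saraf \cite{BCIKS20} on proximity gaps.

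Our interpolation step is a form of the degree reduction of Guth and Katz \cite{GK15}. We carry it out with a random ordering, a device known from target set selection \cite{ABW10} and graph rigidity \cite{Vil25}. Differentiating an interpolant of least degree is familiar from the joints problem \cite{KSS10,Qui10}. For Theorem~\ref{thm:i3} we prove a Hilbert irreducibility statement that uses both directions at once. Its proof combines an auxiliary function with the product formula, in the spirit of Bombieri \cite{Bom83}, and a local estimate of the type proved by Dwork and Robba \cite{DR79}. The last step is the resultant argument of \cite{PS94}.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation and reduces the problem to subgraphs of large minimum degree. Section~\ref{sec:general} proves Theorems~\ref{thm:i1} and~\ref{thm:i2}. Section~\ref{sec:prime} proves Theorem~\ref{thm:i3}.

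\section{Preliminaries}\label{sec:prelim}

Throughout, $d\ge1$ is an integer, $0<\eps\le1$, and $A,B\subseteq\F$ have size $n$. A polynomial has \emph{individual degree} at most $d$ if its degree in each variable is at most $d$. Subscripts $X,Y,Z$ denote partial derivatives.

\begin{definition}[Table and agreement graph]
A \emph{table} consists of polynomials $r_b\in\F[X]$ for $b\in B$ and $c_a\in\F[Y]$ for $a\in A$, all of degree at most $d$. Its \emph{agreement graph} has the $n$ rows and $n$ columns as vertices, and an edge $(a,b)$ whenever $r_b(a)=c_a(b)$. A polynomial $Q$ of individual degree at most $d$ \emph{explains} row $b$ if $Q(X,b)=r_b$, column $a$ if $Q(a,Y)=c_a$, and an edge if it explains both ends.
\end{definition}

\begin{definition}[Decodability]
A table is \emph{$\eps$-decodable} if there are disjoint vertex sets $V_1,\ldots,V_L$ with $L\le8/\eps$, and polynomials $Q_1,\ldots,Q_L\in\F[X,Y]$ of individual degree at most $d$, such that $Q_i$ explains every vertex of $V_i$, and all but at most $\eps n^2$ edges have both ends in the same $V_i$.
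\end{definition}

\begin{remark}\label{rem:single}
Suppose an $\eps$-decodable table has agreement $\alpha>\eps$, and $V_i$ has $x_in$ rows and $y_in$ columns. Then $\sum_i x_iy_i\ge\alpha-\eps$ and $\sum_i\sqrt{x_iy_i}\le1$. Hence $x_iy_i\ge(\alpha-\eps)^2$ for some $i$, and $Q_i$ explains at least $(\alpha-\eps)^2n^2$ edges.
\end{remark}

Both soundness proofs use the parameters
\[
t:=\eps n/4,\qquad k:=\lceil 16/\eps\rceil\le 17/\eps,\qquad D:=kd.
\]
A \emph{core} is a nonempty induced subgraph of the agreement graph with minimum degree at least $t$.

\begin{lemma}[Reduction to cores]\label{lem:peel}
Let $n\ge32d/\eps^2$. Suppose that in every core, at least $t/2$ rows are explained by a single polynomial over the algebraic closure of $\F$. Then the table is $\eps$-decodable.
\end{lemma}
\begin{proof}
Since $t/2\ge d+1$, such a polynomial has coefficients in $\F$ by Lagrange interpolation in $Y$.

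We delete vertices until none remain. If some vertex has fewer than $t$ remaining neighbors, we delete it. These steps lose at most $2nt=\eps n^2/2$ edges in total. Otherwise the remaining graph is a core. We take the polynomial $Q_i$ given by the hypothesis, and delete the set $V_i$ of all remaining vertices that it explains. This happens at most $2n/t=8/\eps$ times.

A vertex not explained by $Q_i$ has at most $d$ neighbors in $V_i$, since its polynomial agrees with the restriction of $Q_i$ at each of them. So the steps of the second kind lose at most $(8/\eps)\cdot2nd\le\eps n^2/2$ edges that do not lie inside a set $V_i$.
\end{proof}

We also use a standard property of resultants. Let $f,g\in\F[X,Y]$, and suppose that the leading coefficient of $f$ in $X$ does not vanish at $Y=b$. Then
\begin{equation}\label{eq:res}
\ord_{Y=b}\Res_X(f,g)\ \ge\ \deg\gcd\big(f(X,b),g(X,b)\big),
\end{equation}
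because the right side is the corank of the Sylvester matrix at $Y=b$.

\section{Tight Bounds over Arbitrary Fields}\label{sec:general}

In this section, we determine the grid size needed over general fields. We view row $b$ as the curve $(X,b,r_b(X))$ in three-dimensional space, and column $a$ as the curve $(a,Y,c_a(Y))$. An edge $(a,b)$ is then the point $(a,b,r_b(a))$ where the two curves meet.

In Section~\ref{sec:surface}, we place all curves of a core on a surface whose degree does not depend on $n$. In Section~\ref{sec:lift}, we extract a polynomial from this surface. In Section~\ref{sec:lower}, we give the matching examples.

\subsection{A Surface of Low Degree through a Core}\label{sec:surface}

Let $\mathcal P$ be the span of the monomials $X^iY^jZ^l$ with $i+dl\le D$ and $j+dl\le D$. This space is closed under partial derivatives, and it contains every factor of each of its nonzero members. A member of $\mathcal P$ has degree at most $k$ in $Z$, and its restriction to a row or column has degree at most $D$.

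\begin{lemma}[Interpolation]\label{lem:surface}
Let $\F$ be algebraically closed and let $t>D$. For every core there is $P\in\mathcal P$ such that $P$ vanishes on all rows and columns of the core, and $P_Z$ is nonzero at some edge of the core.
\end{lemma}
\begin{proof}
Order the vertices of the core uniformly at random, and let $e(v)$ be the number of neighbors that precede $v$. It is uniform on $\{0,\ldots,\deg v\}$. Therefore
\[
\mathbb E\sum_v\max\{0,D+1-e(v)\}\ \le\ 2n\cdot\frac{(D+1)(D+2)}{2t}\ \le\ \frac k3(D+1)^2,
\]
where we used $n/t\le k/4$ and $D+2\le\frac43(D+1)$. Fix an order for which the sum satisfies this bound. On the curve of each $v$, mark $\max\{0,D+1-e(v)\}$ points that are not edges. We have
\[
\dim\mathcal P=\sum_{s=0}^k(sd+1)^2\ \ge\ (D+1)^2\sum_{s=0}^k\frac{s^2}{k^2}\ >\ \frac k3(D+1)^2,
\]
so some nonzero member of $\mathcal P$ vanishes at all marked points. By induction along the order, it vanishes on every curve of the core: the marked points on $v$ and the edges to earlier neighbors give at least $D+1$ distinct zeros on $v$.

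Among the nonzero members of $\mathcal P$ that vanish on all these curves, choose $P$ of least total degree. It is not constant. Suppose that $P_Z$ vanishes at every edge of the core. Differentiating along the row and the column of an edge $(a,b)$ gives $P_X+r_b'P_Z=0$ and $P_Y+c_a'P_Z=0$ at that edge. So all three partial derivatives vanish at every edge. Since $t>D$, they vanish on every curve, and by minimality they are zero polynomials. This is impossible in characteristic zero. In characteristic $p$ it makes $P$ a $p$-th power, which contradicts minimality.
\end{proof}

Given such a $P$, we call an edge of the core \emph{regular} if $P_Z$ is nonzero there. If a vertex has a regular edge, then $P_Z$ restricts to a nonzero polynomial of degree at most $D$ on its curve. Hence
\begin{equation}\label{eq:regular}
\text{each end of a regular edge is incident to at least $t-D$ regular edges.}
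\end{equation}

\subsection{Soundness when $n=\Omega(d^2/\eps^3)$}\label{sec:lift}

\begin{theorem}[Soundness over arbitrary fields]\label{thm:general}
Over every field, if $n\ge2400\,d^2/\eps^3$, then every table is $\eps$-decodable.
\end{theorem}
\begin{proof}
We verify the hypothesis of Lemma~\ref{lem:peel}, and so may take $\F$ to be algebraically closed. Note that $t\ge600d^2/\eps^2>2D^2$. Fix a core, a polynomial $P$ from Lemma~\ref{lem:surface}, and a regular edge $(a,b)$. Expand $P$ around column $a$:
\[
P\big(a+U,\,Y,\,c_a(Y)+V\big)=\sum_{i,l}p_{il}(Y)\,U^iV^l .
\]
Every $p_{il}$ has degree at most $D$, and $p_{00}=0$. The coefficient $s:=p_{01}$ is the restriction of $P_Z$ to the column, so it is nonzero. By Hensel's lemma, the expansion has a unique root $V=\sum_{j\ge1}v_j(Y)U^j$ with $v_j\in\F(Y)$.

\begin{claim}\label{cl:hensel}
We have $v_j=u_j/s^{2j-1}$ for a polynomial $u_j$ of degree at most $(2j-1)D$.
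\end{claim}

To see this, substitute $U=s^2\tilde U$ and $V=s\tilde V$, and divide by $s^2$. The equation becomes
\[
\tilde V=-\sum_{2i+l\ge2}p_{il}\,s^{2i+l-2}\,\tilde U^i\tilde V^l,
\qquad\text{where}\quad \tilde V=\sum_{j\ge1}u_j\tilde U^j .
\]
Thus $u_j$ is a sum of terms $-p_{il}s^{2i+l-2}u_{j_1}\cdots u_{j_l}$ with $i+j_1+\cdots+j_l=j$ and all $j_\nu<j$. By induction, each term is a polynomial of degree at most $\big(2i+l-1+\sum_\nu(2j_\nu-1)\big)D=(2j-1)D$. This proves Claim~\ref{cl:hensel}.

Let $(a,b')$ be any regular edge at column $a$. Then $s(b')\ne0$, so we may set $Y=b'$ in the series $c_a+V$. The result is a power series root of $P(X,b',Z)$ with value $c_a(b')$ at $X=a$. The polynomial $r_{b'}$ is also such a root, and regularity makes this root unique. Consequently $u_j(b')=0$ for all $j>d$. By \eqref{eq:regular}, there are at least $t-D>(2D-1)D$ choices of $b'$. Hence $u_j=0$ for $d<j\le D$.

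Now define
\[
\Phi:=c_a(Y)+\sum_{j=1}^d v_j(Y)(X-a)^j\ \in\ \F(Y)[X].
\]
It agrees with the root $c_a+V$ modulo $(X-a)^{D+1}$. So $P(X,Y,\Phi)$ is divisible by $(X-a)^{D+1}$. Its degree in $X$ is at most $D$, and therefore $P(X,Y,\Phi)=0$. Moreover, $\Phi(X,b')=r_{b'}$ for every regular edge $(a,b')$.

The same argument along row $b$ gives a root $\Psi\in\F(X)[Y]$ of $P$, of degree at most $d$ in $Y$. The denominators of $\Phi$ and $\Psi$ do not vanish at $(a,b)$. Both are therefore roots of $P$ in $\F[[X-a,Y-b]]$ with constant term $r_b(a)$, and regularity gives $\Phi=\Psi$. This common series has degree at most $d$ in each variable, so it is a polynomial. It explains at least $t-D\ge t/2$ rows of the core.
\end{proof}

\subsection{A Matching Lower Bound}\label{sec:lower}

In this subsection, we realize the incidence graph of points and hyperplanes in a projective space as an agreement graph.

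\begin{theorem}[Optimality of $d^2/\eps^3$]\label{thm:lower}
Let $q$ be a prime power, let $m\ge2$, and put $e_i:=(q^i-1)/(q-1)$. There is a table over $\F_{q^{2m}}$ with $n=e_{2m}$ and $d=e_{m-1}$ whose agreement $\alpha$ satisfies
\[
\frac1{q+1}\le\alpha\le\frac1q\qquad\text{and}\qquad n\ge\frac{2}{27}\cdot\frac{d^2}{\alpha^3}.
\]
Every $Q$ of individual degree at most $d$ explains at most $n$ of its edges. Moreover, $Q(a,b)=r_b(a)=c_a(b)$ holds for at most $(2d+1)n$ pairs.
\end{theorem}
\begin{proof}
Let $A=B=\{x^{q-1}:x\in\F_{q^{2m}}^*\}$. The map $x\mapsto x^{q-1}$ identifies this set with the $n$ one-dimensional $\F_q$-subspaces of $\F_{q^{2m}}$. Define
\[
r_b(X):=\sum_{i=0}^{m-1}b^{e_{i+m}}X^{e_i},\qquad
c_a(Y):=-\sum_{i=0}^{m-1}a^{e_{i+m}}Y^{e_i}.
\]
For $a=x^{q-1}$ and $b=y^{q-1}$, we have
\[
xy\,\big(r_b(a)-c_a(b)\big)=\sum_{i=0}^{m-1}\Big(x^{q^i}y^{q^{i+m}}+x^{q^{i+m}}y^{q^i}\Big)=\Tr\big(xy^{q^m}\big),
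\]
where $\Tr$ is the trace to $\F_q$. The right side is a nondegenerate $\F_q$-bilinear form, and the edges are its orthogonal pairs. Hence $\alpha=e_{2m-1}/e_{2m}$, which lies between $1/(q+1)$ and $1/q$. Using $d\le2q^{m-2}$ and $1/\alpha\le3q/2$, we get $d^2/\alpha^3\le\frac{27}2q^{2m-1}\le\frac{27}2n$.

The rows and the columns explained by $Q$ span mutually orthogonal subspaces. Their dimensions $i$ and $j$ satisfy $i+j\le2m$, so $Q$ explains at most $e_ie_j\le n$ edges. Finally, an unexplained row or column agrees with $Q$ in at most $d$ points, which gives the last assertion.
\end{proof}

The bound $(2d+1)n$ is $O((\alpha n)^{3/2})$, whereas a sound test would give order $(\alpha n)^2$ by Remark~\ref{rem:single}. So the examples also rule out the weaker conclusion that asks only for pointwise agreement with $Q$.

\begin{remark}\label{rem:paley}
A quadratic grid can be necessary even when the characteristic exceeds $d$. Let $p$ be an odd prime, $A=B=\F_{p^2}$, and $d=(p+1)/2$. Put $r_b=(X-b^p)^d$ and $c_a=(a^p-Y)^d$. With $z=a-b^p$, the two values at $(a,b)$ are $z^d$ and $z^{pd}$. They are equal exactly when $z$ is a square, so the agreement exceeds $1/2$. The matrix of quadratic characters $\chi(a-b^p)$ has operator norm $\sqrt n$, so every complete bipartite subgraph has at most $(\sqrt n+1)^2$ edges.
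\end{remark}

\section{Grids of Linear Size in Large Characteristic}\label{sec:prime}

In this section, we prove Theorem~\ref{thm:i3}. The proof of Theorem~\ref{thm:general} loses a factor of $D$ because it expands a root to order $D$. Here we work along the branch curve of the surface instead. We begin with some background. The field $\F$ is algebraically closed until Theorem~\ref{thm:prime}.

\paragraph*{Heights and ramification.}
Let $\K$ be an algebraic closure of $\F(Y)$. Let $\LL\subseteq\K$ have finite degree $\ell$ over $\F(Y)$. Each place $w$ of $\LL$ over $\F$ has a valuation $\ord_w$ onto $\mathbb Z$, and the completion at $w$ is a field $\F((y))$. The product formula says that $\sum_w\ord_wz=0$ for $z\in\LL^*$. The \emph{height}
\[
\hgt(z):=\frac1\ell\sum_w\max\{0,-\ord_wz\}
\]
does not depend on the choice of $\LL\ni z$. It satisfies $\hgt(Y)=1$, $\hgt(1/z)=\hgt(z)$, and $\hgt(z-z')\le\hgt(z)+\hgt(z')$. View a nonzero $f\in\F[X,Y]$ as a polynomial in $X$. By Gauss's lemma, the heights of its roots in $\K$, counted with multiplicity, sum to at most $\deg_Yf$.

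We need the following classical description of tame covers.

\begin{theorem}[Abhyankar \cite{Abh55}; see also {\cite[Expos\'es X.3 and XIII.5]{SGA1}}]\label{thm:abh}
Let $M$ be a finite Galois extension of the fraction field of $\F[[y,u]]$, whose degree is nonzero in $\F$. Suppose that $M$ is unramified at every prime of height one other than $(y)$ and $(u)$. Then $M$ embeds in the fraction field of $\F[[y^{1/e},u^{1/e}]]$ for some positive integer $e$ that is nonzero in $\F$.
\end{theorem}

The main step is the next lemma. One direction alone would not suffice for it: the polynomial $T^2-Y$ has a root in $\F[X]$ after every substitution $Y=b$.

\begin{lemma}[Irreducibility in one of two directions]\label{lem:hilbert}
Let $\kappa\ge2$ and $D\ge1$ be integers, and let $\F$ have characteristic zero or greater than $\kappa^2D$. Let $H=T^\kappa+H_1T^{\kappa-1}+\cdots+H_\kappa$ be irreducible in $\F[X,Y,T]$, where $H_i\in\F[X,Y]$ has individual degree at most $iD$. Then at least one of the sets
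\[
\{b\in\F: H(X,b,T)\text{ has a root in }\F[X]\},\qquad
\{a\in\F: H(a,Y,T)\text{ has a root in }\F[Y]\}
\]
has at most $9\kappa^4D$ elements.
\end{lemma}
\begin{proof}
Let $K=\F(X,Y)[T]/(H)$. By the assumption on the characteristic, $K/\F(X,Y)$ is separable, all its ramification is tame, and its residue extensions are separable. The discriminant $\Delta\in\F[X,Y]$ of $H$ is nonzero and has individual degree at most $\kappa^2D$. Let $\Gamma$ be the product of the distinct irreducible polynomials of $\F[X,Y]$ that ramify in $K$. Then $\Gamma$ divides $\Delta$, and the integral closure of $\F(Y)[X,1/\Gamma]$ in $K$ is finite \'etale over this ring.

\paragraph*{Choice of direction.}
Suppose that $\Gamma$ is constant. Over $\K$, each component of the curve $H=0$ then gives a tame cover of the $X$-line ramified only at infinity. By the Riemann--Hurwitz formula, such a cover has degree one. So all roots of $H$ lie in $\K[X]$. The same holds with the variables exchanged. Take a point $(a,b)$ with $\Delta(a,b)\neq0$, and a root of $H$ in $\F[[X-a,Y-b]]$. This series has finite degree in each variable, so it is a polynomial. That contradicts irreducibility.

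Thus $\Gamma$ is not constant. Exchanging the variables if necessary, we may assume that
\[
h:=\deg_X\Gamma\ \ge\ v:=\deg_Y\Gamma,\qquad 1\le h\le\kappa^2D .
\]
As $\Gamma$ is squarefree and the characteristic is zero or greater than $h$, it has $h$ distinct roots $\xi_1,\ldots,\xi_h\in\K$. Let $\mathcal B$ be a set of $N\geq 1$ values $b$ for which $H(X,b,T)$ has a root $f_b\in\F[X]$. The bounds on the $H_i$ force $\deg f_b\le D$. We will show that $N\le9\kappa^4D$.

\paragraph*{An auxiliary function.}
Consider polynomials $g=\sum_{l<\kappa}g_l(X,Y)T^l$ with
\[
\deg_Xg_l<2\kappa^2D,\qquad \deg_Yg_l\le J_0:=\Big\lfloor\frac N\kappa+\frac N{2\kappa^2}\Big\rfloor .
\]
Put $I:=2\kappa^2D+\kappa D$ and $J:=J_0+\kappa D$. There are $2\kappa^3D(J_0+1)>NI$ coefficients, and each identity $g(X,b,f_b(X))=0$ imposes at most $I$ linear conditions. Fix a nonzero $g$ that satisfies these identities for all $b\in\mathcal B$.

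For a root $\omega$ of $H$, write $g(\omega)$ for $g(X,Y,\omega)$. It is nonzero because $H$ is irreducible. The norm $\mathcal N=\prod_\omega g(\omega)=\Res_T(H,g)$ is thus a nonzero element of $\F[X,Y]$. Giving $T$ weight $D$ shows that $\deg_X\mathcal N\le\kappa I$ and $\deg_Y\mathcal N\le\kappa J$. Also, $Y-b$ divides $\mathcal N$ for every $b\in\mathcal B$.

For each $i$, expand the $\kappa$ roots of $H$ as Puiseux series in $X-\xi_i$ over $\K$. This is possible by tameness, and the exponents are nonnegative since $H$ is monic. Call a root \emph{plain} if all its exponents are integers. Since $\xi_i$ is a simple root of a ramified prime, some root is not plain, and neither are its conjugates. So at most $\kappa-2$ roots are plain. Write
\[
\theta_i:=\prod_{\omega\text{ plain}}g(\omega)=\lambda_i\,(X-\xi_i)^{m_i}+\text{higher terms},\qquad\lambda_i\in\K^*,
\]
where an empty product is $1$. The integer $m_i$ is at most the multiplicity of $\xi_i$ as a root of $\mathcal N/\prod_{b\in\mathcal B}(Y-b)$. Hence
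\begin{equation}\label{eq:heights}
\sum_im_i\le\kappa I,\qquad\sum_im_i\hgt(\xi_i)\le\kappa J-N,\qquad\sum_i\hgt(\xi_i)\le v .
\end{equation}

\paragraph*{Local estimates.}
Let $\LL$ be a finite extension of $\F(Y)$, of degree $\ell$, containing all $\xi_i$ and $\lambda_i$. For an index $i$ and a place $w$ of $\LL$, put
\[
\rho_{i,w}:=\max\big(\{0\}\cup\{\ord_w(\xi_i-\xi_j):j\ne i\}\big),
\]
\[
\mu_{i,w}:=\max\{0,-\ord_w\xi_i\},\qquad
\nu_w:=\max\{0,-\ord_wY\}.
\]

\begin{claim}\label{cl:local}
For all $i$ and $w$,
\[
\ord_w\lambda_i\ \ge\ -m_i\rho_{i,w}-(\kappa-2)(I\mu_{i,w}+J\nu_w).
\]
If $\rho_{i,w}=\mu_{i,w}=0$ and $\ord_w(Y-b)>0$ for some $b\in\mathcal B$ with $\Delta(X,b)\not\equiv0$, then $\ord_w\lambda_i\ge\ord_w(Y-b)$.
\end{claim}

To prove the claim, we drop the subscripts on $\rho,\mu,\nu$. Identify the completion at $w$ with $\F((y))$, and extend this to an embedding of $\K$ in an algebraic closure of $\F((y))$. Substitute $X=\xi_i+y^\rho u$, and let $R=\F[[y,u]]$. For $j\ne i$, the choice of $\rho$ makes
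\[
X-\xi_j=(\xi_i-\xi_j)\Big(1+\frac{y^\rho}{\xi_i-\xi_j}\,u\Big)
\]
an integer power of $y$ times a unit of $R$. So $\Gamma$ is the product of $u$, an integer power of $y$, and a unit. The localization of $R$ at any prime of height one other than $(y)$ and $(u)$ therefore contains $\F(Y)[X,1/\Gamma]$. Since being \'etale is preserved by base change, the splitting field of $H$ over the fraction field of $R$ is unramified at all these primes. Its degree divides $\kappa!$, so Theorem~\ref{thm:abh} applies. Let $R'=\F[[y^{1/e},u^{1/e}]]$ be the resulting ring.

We have $X\in y^{-\mu}R$ and $Y\in y^{-\nu}R$. For every root $\omega$ of $H$, the element $y^{(\mu+\nu)D}\omega$ is thus integral over $R$, and so lies in $R'$. It follows that $g(\omega)\in y^{-I\mu-J\nu}R'$. Read as series in $u^{1/e}$, these $\kappa$ roots are the Puiseux series above, with $y^\rho u$ in place of $X-\xi_i$. Hence
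\[
\theta_i\in y^{-(\kappa-2)(I\mu+J\nu)}R' .
\]
The coefficient of $u^{m_i}$ in $\theta_i$ is $\lambda_iy^{\rho m_i}$, which gives the first assertion.

In the second assertion $\rho=\mu=\nu=0$, so all roots lie in $R'$. Since $\Delta(X,b)\not\equiv0$, they are distinct modulo the prime $y^{1/e}$. Exactly one of them, say $\omega$, is congruent to $f_b(X)$. The automorphisms $u^{1/e}\mapsto\zeta u^{1/e}$ with $\zeta^e=1$ permute the roots and fix $f_b(X)$. They therefore fix $\omega$, so $\omega$ is plain.

Now $Y-b$ is a power of $y$ times a unit, and it divides
\[
H(X,Y,f_b(X))=\prod_{\omega'}\big(f_b(X)-\omega'\big).
\]
The factors with $\omega'\ne\omega$ are not divisible by $y^{1/e}$, so $Y-b$ divides $f_b(X)-\omega$ in $R'$. Modulo $Y-b$ we get $g(\omega)\equiv g(X,b,f_b(X))=0$. Thus $Y-b$ divides $\theta_i$, and in particular its coefficient $\lambda_i$. This proves Claim~\ref{cl:local}.

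\paragraph*{Counting zeros and poles.}
Discard the values $b\in\mathcal B$ for which $\Delta(X,b)\equiv0$ or $\deg\Gamma(X,b)<h$. At least $N-2\kappa^2D$ values remain. Let $b$ be one of them, and let $w$ be a place with $\ord_w(Y-b)>0$. The $\xi_i$ are integral at $w$ and reduce to the roots of $\Gamma(X,b)$. Each index $i$ that gives a simple root has $\rho_{i,w}=\mu_{i,w}=0$. By \eqref{eq:res}, the number of other indices is at most $2\ord_{Y=b}\Res_X(\Gamma,\Gamma_X)$.

This resultant is nonzero and has degree at most $2hv$. Moreover, the zeros of $Y-b$ in $\LL$ have total order $\ell$. So the second part of Claim~\ref{cl:local} gives
\[
\frac1\ell\sum_{i,w}\max\{0,\ord_w\lambda_i\}\ \ge\ h(N-2\kappa^2D)-4hv\ \ge\ h(N-6\kappa^2D).
\]
For the poles, note that $\frac1\ell\sum_w\rho_{i,w}\le\sum_{j\ne i}\hgt(\xi_i-\xi_j)\le h\hgt(\xi_i)+v$. The first part of Claim~\ref{cl:local} and \eqref{eq:heights} now give
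\[
\frac1\ell\sum_{i,w}\max\{0,-\ord_w\lambda_i\}\ \le\ h(\kappa J-N)+\kappa Iv+(\kappa-2)(Iv+Jh).
\]
The two left sides are equal by the product formula. Using $v\le h$ and dividing by $2h$, we obtain
\[
N\le(\kappa-1)J+\kappa I+3\kappa^2D .
\]
Finally, $(\kappa-1)J\le N-\frac N{2\kappa}+\kappa^2D$. Hence $\frac N{2\kappa}\le2\kappa^3D+5\kappa^2D\le\frac92\kappa^3D$, as required.
\end{proof}

\begin{theorem}[Soundness in large characteristic]\label{thm:prime}
Let $\F$ be any field of characteristic zero or at least $n$. If $n\ge10^8\,d/\eps^6$, then every table is $\eps$-decodable.
\end{theorem}
\begin{proof}
We again verify the hypothesis of Lemma~\ref{lem:peel} over the algebraic closure. Since $44\cdot17^5<10^8$, we have $n\ge t\ge11k^4D$. In particular, the characteristic is zero or greater than $k^2D$.

Fix a core, a polynomial $P$ from Lemma~\ref{lem:surface}, and a regular edge $(a,b)$. Every row and column of the core lies on some irreducible factor of $P$. Exactly one irreducible factor vanishes at a regular edge, so this factor contains both ends of the edge. Let $P^*$ be the factor that vanishes at $(a,b)$. By \eqref{eq:regular}, it contains at least $t-D\ge10k^4D$ rows of the core, and at least as many columns.

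Let $\kappa=\deg_ZP^*$. Then $1\le\kappa\le k$, because $P^*_Z$ is nonzero at the edge. Let $S(X,Y)$ be the coefficient of $Z^\kappa$ in $P^*$. The polynomial
\[
H(X,Y,T):=S^{\kappa-1}P^*(X,Y,T/S)
\]
is monic in $T$ and irreducible, and its coefficient of $T^{\kappa-i}$ has individual degree at most $iD$. Each row $b'$ on $P^*$ gives the root $S(X,b')\,r_{b'}(X)$ of $H(X,b',T)$, and similarly for columns. Lemma~\ref{lem:hilbert} therefore forces $\kappa=1$.

Thus $P^*=SZ-S_0$, where $S$ and $S_0$ are coprime and have individual degree at most $D$. Suppose that $S$ is not constant. By symmetry, assume that $h:=\deg_XS\ge\deg_YS$. Then $\Res_X(S,S_0)$ is nonzero and has degree at most $2hD$. For every row $b'$ on $P^*$, the polynomial $S(X,b')$ divides $S_0(X,b')$. For all but at most $D$ of these rows it has degree $h$, and then the resultant vanishes at $b'$ to order at least $h$ by \eqref{eq:res}. So $P^*$ contains at most $3D$ rows, a contradiction.

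Hence $Q:=S_0/S$ is a polynomial, and it restricts to the given polynomial on every row and column that lies on $P^*$. For $i>d$, the coefficient of $X^i$ in $Q$ has degree at most $D$ and vanishes at more than $D$ values of $Y$, so it is zero. The same holds with the variables exchanged. Therefore $Q$ has individual degree at most $d$, and it explains at least $t-D\ge t/2$ rows of the core.
\end{proof}

The proof uses only that the characteristic is zero or greater than $k^2D=O(d/\eps^3)$. For fixed $\eps$, Remark~\ref{rem:paley} shows that a lower bound of order $d$ on a positive characteristic cannot be avoided.

\end{document}
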